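# Purely magnetic tunneling in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the splitting of the two lowest eigenvalues of $(-ih\nabla-A)^2$ on $\mathbb R^3$ when the strength of a smooth magnetic field has two symmetric non-degenerate positive minima. If the wells are joined by a unique field-line arc of least action $S$, the splitting is asymptotic to $Ch^{5/4}e^{-S/\sqrt h}$, with an explicit $C>0$. Two arcs of equal action produce Aharonov–Bohm interference. If no field line joins the wells, the splitting is $O(e^{-D/\sqrt h})$ for every $D$.

## 1. Introduction

Let $A\in C^\infty(\mathbb R^3,\mathbb R^3)$, also regarded as a 1-form. Put $\mathbf B=\operatorname{curl}A$, $b=|\mathbf B|$ and $\tau=\mathbf B/b$. We assume:

- **(H1)** $b_0:=\inf b>0$, $\liminf_{|x|\to\infty}b>b_0$, and $|\nabla\mathbf B|\le Cb$.
- **(H2)** $b=b_0$ at exactly two points $p_-,p_+$ (the wells), and these minima are non-degenerate.
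- **(H3)** Some Euclidean isometry $\sigma$ satisfies $\sigma(p_-)=p_+$ and $\sigma^*dA=\pm dA$.

Let $\lambda_1(h)\le\lambda_2(h)$ be the two lowest eigenvalues of $\mathscr L_h=(-ih\nabla-A)^2$ on $L^2(\mathbb R^3)$. The tunneling problem is to find the size of $\lambda_2-\lambda_1$ as $h\to0$.

### 1.1 Previous results

For electric wells the problem was solved by Simon [S] and Helffer–Sjöstrand [HS]. For purely magnetic wells it was raised by Helffer and Mohamed [HM, Remark 3.4], who expected the order $e^{-C/\sqrt h}$; see the account in [FGMR].

The known formulas are two-dimensional. Bonnaillie-Noël, Hérau and Raymond [BHR] treated wells created by a Neumann boundary. Fournais, Morin and Raymond [FMR] treated radial wells. Fournais, Guedes Bonthonneau, Morin and Raymond [FGMR] obtained $c_0h^{3/2}e^{-S/h}$ for a class of partially analytic fields with mild variations, so the expected order is wrong in dimension two. A lower bound is not automatic: with a magnetic field and electric wells, the splitting can vanish [FSW].

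In dimension three, Helffer and Kordyukov [HK] constructed quasimodes for one well. Helffer, Kordyukov, Raymond and Vũ Ngọc [HKRV] described the low spectrum of one well modulo $O(h^\infty)$. For two wells, Agmon estimates as in [HM], based on the isotropic metric $(b-b_0)dx^2$, give an upper bound $O(e^{-c/\sqrt h})$. To my knowledge, neither the true exponential rate nor a general lower bound was known.

### 1.2 New results

The *action* of an arc of a field line is $\int\sqrt{b-b_0}\,ds$, where $s$ is arc length. Let $d_{\mathbf B}(x,x')$ be the least action of such an arc joining $x$ and $x'$, or $+\infty$ if there is none. Put
$$S=d_{\mathbf B}(p_-,p_+).$$

**Theorem 1.** Assume (H1)–(H3). Exactly one of the following cases occurs.

(a) *$S<\infty$ and there is one minimizing arc $\Gamma$.* Then, with the constant $C_\Gamma>0$ of (2) below,
$$\lambda_2-\lambda_1=(C_\Gamma+o(1))\,h^{5/4}e^{-S/\sqrt h}.$$

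(b) *$S<\infty$ and there are two minimizing arcs $\Gamma,\Gamma'$, forming a closed field line.* Let $\Xi=\oint A$ be the flux through it. Then, for a real constant $\varkappa$,
$$\lambda_2-\lambda_1=\Big(\big|C_\Gamma+C_{\Gamma'}e^{i(\Xi/h+\varkappa)}\big|+o(1)\Big)h^{5/4}e^{-S/\sqrt h}.$$

(c) *$S=\infty$.* Then $\lambda_2-\lambda_1=O(e^{-D/\sqrt h})$ for every $D>0$.

Thus the order expected by Helffer and Mohamed does occur in dimension three, but only along field lines. The same degenerate distance controls the decay of eigenfunctions.

**Theorem 2.** Assume (H1) and (H2). Let $C_0>0$, let $Q\subset\mathbb R^3$ be compact, and let $0<D<\inf_{x\in Q}\min_\pm d_{\mathbf B}(x,p_\pm)$. For small $h$, every normalized eigenfunction $\psi$ of $\mathscr L_h$ with eigenvalue at most $b_0h+C_0h^{3/2}$ satisfies $\sup_Q|\psi|\le e^{-D/\sqrt h}$.

No analyticity, smallness or continuous symmetry is assumed.

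### 1.3 The constant

Let $\mathcal F_s$ be the flow of $\tau$. Given a field line, take a small transversal disc with coordinates $y$, centred on the line, in which $dA$ restricts to $dy_1\wedge dy_2$. We use the parametrization $(s,y)\mapsto\mathcal F_s(y)$. Since $dA(\tau,\cdot)=0$, we have
$$\tau=\partial_s,\qquad dA=dy_1\wedge dy_2,\qquad dx=b^{-1}ds\,dy .$$

Let $p=(s_p,0)$ be a well, and let $\mathsf s_p(y)$ be the local minimum point of $b(\cdot,y)$ near $s_p$. Set
$$m_p(y)=b(\mathsf s_p(y),y),\qquad \omega_p(y)=\big(\tfrac12\partial_s^2b(\mathsf s_p(y),y)\big)^{1/2},\qquad M_p=\operatorname{Hess}m_p(0)>0 .$$
By (H3), $\omega_0:=\omega_p(0)$ is the same for both wells. On $L^2(\mathbb R_z)$ let $X=(z,-D_z)$, where $D_z=-i\partial_z$. The harmonic oscillator
$$H_p(X)=\tfrac12X\cdot M_pX+\nabla\omega_p(0)\cdot X \tag{1}$$
has simple eigenvalues $e_{p,0}<e_{p,1}<\cdots$ and normalized eigenfunctions $f_{p,n}$. We abbreviate the index $p_\pm$ to $\pm$.

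If $S<\infty$, label the wells so that $\Gamma=[s_-,s_+]\times\{0\}$. Put $w(s)=\sqrt{b(s,0)-b_0}$, and let $s_*$ divide $\Gamma$ into two arcs of equal action. Define
$$k=\int_{s_-}^{s_+}\frac{\nabla_yb(s,0)}{2w(s)}\,ds\in\mathbb R^2,$$
$$C_\Gamma=4\sqrt{\frac{\omega_0}{\pi}}\;w(s_*)\exp\Big(\int_{s_-}^{s_*}\frac{\omega_0-w'}{2w}\,ds+\int_{s_*}^{s_+}\frac{\omega_0+w'}{2w}\,ds\Big)\,\big|\langle e^{-k\cdot X}f_{-,0},f_{+,0}\rangle\big| .\tag{2}$$
The integrands are bounded. The last factor is a convergent Gaussian integral, so it is nonzero. The other factors form the usual one-dimensional tunneling constant. In case (b), $C_{\Gamma'}$ is defined in the same way from the parameter interval of $\Gamma'$ that ends at $s_-$.

**Example.** Let $\beta(x_3)=1+(x_3^2-1)^2$ and $\mathbf B=(-\frac12\beta'x_1,-\frac12\beta'x_2,\beta+x_1^2+x_2^2)$. By symmetry the last factor in (2) is $1$, and
$$\lambda_2-\lambda_1\sim16\sqrt{2/\pi}\;h^{5/4}e^{-4/(3\sqrt h)}.$$

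### 1.4 Method

We start from the idea of Bonthonneau and Raymond [BR] for two-dimensional wells. The leading magnetic WKB equation factors through a Cauchy–Riemann equation, and so leaves a whole function undetermined. That function is fixed by the solvability of later transport equations at the points where the transport field vanishes. Section 3 carries this out along a field line.

We then show that the true eigenfunctions satisfy the transversal Cauchy–Riemann equation approximately, even in weighted spaces whose weights have arbitrarily large transversal slope (Lemma 6). The proof uses powers of an annihilation operator, in the spirit of Treves' concatenations [T]. The logarithmic correction of the weight in Section 6 comes from [HS]. Section 7 uses a form of Herring's flux formula [H].

## 2. Two factorizations

Put $\varepsilon=\sqrt h$, $\Pi=-i\varepsilon\nabla-A/\varepsilon$ and $P=\Pi^2=\mathscr L_h/h$. Let $E_i=\lambda_i/h$. Inner products are linear in the first slot, and $\varepsilon$ is always small.

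We have $\Pi\times\Pi=i\mathbf B$, and $\nabla\tau$ is bounded by (H1). Integrating $b=-i\tau\cdot(\Pi\times\Pi)$ by parts gives
$$\int b|u|^2\le\|\Pi u\|^2+C\varepsilon\|\Pi u\|\,\|u\| \tag{3}$$
on the form domain. By Persson's theorem, the spectrum of $P$ is discrete below $b_0+c$ for some $c>0$.

Let $\mathcal D$ be the algebra generated by $\varepsilon$, the $\Pi_j$, and smooth functions independent of $\varepsilon$. We write $\equiv$ for equality modulo $\varepsilon\mathcal D$.

### 2.1 Transversal factorization

For a real vector field $\mathbf e$ let $\Pi_{\mathbf e}=\frac12(\mathbf e\cdot\Pi+\Pi\cdot\mathbf e)$. Then
$$[\Pi_{\mathbf e},\Pi_{\mathbf e'}]=i\,dA(\mathbf e,\mathbf e')-i\varepsilon\Pi_{[\mathbf e,\mathbf e']}.\tag{4}$$
Choose a smooth oriented orthonormal frame $(\mathbf e_1,\mathbf e_2,\mathbf e_3=\tau)$ on $\mathbb R^3$, and write $[\mathbf e_1,\mathbf e_2]=\sum\gamma_i\mathbf e_i$. Set
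$$Q_i=\Pi_{\mathbf e_i}-\varepsilon\gamma_i/2,\qquad a=Q_1+iQ_2,\qquad T=Q_3,\qquad Z=\mathbf e_1+i\mathbf e_2 .$$
Up to $\varepsilon^2$ times smooth functions, $\sum Q_i^2$ equals $P-\varepsilon\Pi_{[\mathbf e_1,\mathbf e_2]}$ and $i[Q_1,Q_2]$ equals $-b+\varepsilon\Pi_{[\mathbf e_1,\mathbf e_2]}$. Hence
$$P=a^*a+T^2+b+\varepsilon^2V \tag{5}$$
with $V$ smooth and real. By (4), $T$ and all functions commute with $\mathcal D$ modulo $\varepsilon\mathcal D$, and $[a,a^*]\equiv2b$. Therefore
$$a^jP\equiv(P+2jb)a^j\qquad(j\ge1).\tag{6}$$

### 2.2 Longitudinal factorization

Fix a well $p$ and drop the index $p$. A *tube* is a set $\mathcal T=I\times\{|y|<r\}$, where $I\ni s_p$ is a bounded open interval and $r$ is small. We require that its closure be embedded by the parametrization of §1.3 and contain no other well.

Write $A=y_1dy_2+d\vartheta_0$, and choose a real function $\vartheta_1$ with $\partial_s\vartheta_1=\gamma_3/2$. In the tube we represent $u$ by $b^{-1/2}e^{-i\vartheta_0/\varepsilon^2-i\vartheta_1}u\in L^2(ds\,dy)$. This identification is unitary, and it gives
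$$T=\varepsilon D_s,\qquad a=\zeta_0\,\varepsilon D_s+\zeta_1\,\varepsilon D_{y_1}+\zeta_2\,(\varepsilon D_{y_2}-y_1/\varepsilon)+\varepsilon\,(\text{smooth function}).\tag{7}$$
Here $Z=\zeta_0\partial_s+\zeta_1\partial_{y_1}+\zeta_2\partial_{y_2}$, so $\operatorname{Im}(\bar\zeta_1\zeta_2)=dA(\mathbf e_1,\mathbf e_2)=b$.

The following functions are smooth on the closed tube:
$$W=\operatorname{sgn}(s-\mathsf s(y))\sqrt{b-m(y)},\qquad W_1=\frac{\partial_sW-\omega(y)}{2W},$$
$$\phi=\int_{\mathsf s(y)}^sW\,ds',\qquad \alpha=\exp\Big(-\int_{\mathsf s(y)}^sW_1\,ds'\Big).$$
Let $q=\varepsilon\partial_s+W+\varepsilon W_1$. Then $q^*q=T^2+b-m-\varepsilon\omega+\varepsilon^2(W_1^2-\partial_sW_1)$. So, with $V_1$ smooth,
$$P=a^*a+q^*q+U,\qquad U=m(y)+\varepsilon\omega(y)+\varepsilon^2V_1 .\tag{8}$$
For fixed $C_0$, and some $c,C>0$,
$$U-E\ge c|y|^2-C\varepsilon^2\quad\text{whenever }E\le b_0+\varepsilon\omega_0+C_0\varepsilon^2.\tag{9}$$
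The function $\Psi=\alpha e^{-\phi/\varepsilon}$ satisfies $q\Psi=0$.

## 3. WKB solutions along a field line

Put $Y=y/\varepsilon$. Identify $L^2(\mathbb R_t)\otimes L^2(\mathbb R_z)$ with $L^2(\mathbb R^2_Y)$ through the unitary map
$$v\mapsto(2\pi)^{-1/2}\int e^{izY_2}v(Y_1-z,z)\,dz .$$
Then $(D_{Y_1},D_{Y_2}-Y_1)$ becomes $\Pi_0=(D_t,-t)$, and $Y$ becomes $X+R$, where $R=(t,D_t)$.

A *Gaussian* is the exponential of a complex quadratic polynomial whose quadratic part has negative definite real part. The identification preserves the class of polynomials times Gaussians. For $\xi\in\mathbb R^2$, the operator
$$e^{\xi\cdot R}v(t)=e^{-i\xi_1\xi_2/2+\xi_1t}\,v(t-i\xi_2)$$
acts on this class, is symmetric on it, and obeys the Baker–Campbell–Hausdorff formula. The commutators $[\xi\cdot R,\xi'\cdot R]$ are purely imaginary scalars. The same facts hold for $X$.

### 3.1 The conjugated operator

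Expand in powers of $\varepsilon$, in the variables $(s,Y)$:
$$\Psi^{-1}a\Psi\sim\sum\varepsilon^j\mathfrak a_j,\qquad \Psi^{-1}a^*\Psi\sim\sum\varepsilon^j\mathfrak a_j^\#,\qquad \Psi^{-1}(P-b_0-\varepsilon\omega_0)\Psi\sim\sum\varepsilon^jP_j .$$
All coefficients are polynomial in $Y$ and smooth in $s$. In the formulas for these operators, functions of $(s,y)$ are evaluated at $y=0$.

Let $\zeta=(\zeta_1,\zeta_2)$, and define $\xi(s)\in\mathbb R^2$ by $\zeta\cdot\xi=Z\phi$. Then $\xi(s_p)=0$, and (7) gives
$$\mathfrak a_0=\zeta\cdot(\Pi_0+i\xi)=e^{\xi\cdot R}(\zeta\cdot\Pi_0)e^{-\xi\cdot R},\qquad \mathfrak a_0^\#=e^{\xi\cdot R}(\bar\zeta\cdot\Pi_0)e^{-\xi\cdot R},\qquad[\mathfrak a_0,\mathfrak a_0^\#]=2b .$$
The only term of $\mathfrak a_1^\#$ that contains an $s$-derivative is $\bar\zeta_0D_s$. By (8),
$$\begin{aligned}
P_0&=\mathfrak a_0^\#\mathfrak a_0,\qquad\qquad P_1=\mathfrak a_0^\#\mathfrak a_1+\mathfrak a_1^\#\mathfrak a_0+2W\partial_s,\\
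P_2&=\mathfrak a_0^\#\mathfrak a_2+\mathfrak a_1^\#\mathfrak a_1+\mathfrak a_2^\#\mathfrak a_0+2(Y\cdot\nabla_yW+W_1)\partial_s-\partial_s^2+H(Y)+V_1,
\end{aligned}$$
where $H$ is the polynomial in (1).

The kernel of $\zeta\cdot\Pi_0$ in $L^2(\mathbb R_t)$ is spanned by the even Gaussian $\exp(i\zeta_2t^2/2\zeta_1)$. Let $g_s^0$ be a normalized multiple of it, smooth in $s$. Put
$$g_s=e^{\xi(s)\cdot R}g_s^0,\qquad \Lambda v=\langle e^{-\xi(s)\cdot R}v,g_s^0\rangle_{L^2(\mathbb R_t)} .$$
Then $\mathfrak a_0g_s=0$, $\Lambda\mathfrak a_0^\#=0$ and $\Lambda g_s=1$. Moreover
$$\Lambda\partial_sg_s=\langle\xi'\cdot Rg_s^0,g_s^0\rangle-\tfrac12[\xi\cdot R,\xi'\cdot R]+\langle\partial_sg_s^0,g_s^0\rangle .$$
The first term vanishes by parity, and the other two are purely imaginary. We can therefore choose the phase of $g_s^0$ so that
$$\Lambda\partial_sg_s=0.\tag{10}$$

Let $\mathcal A_0$ consist of the products of $f_0(z)$ with polynomials in $z$. Let $\mathcal A$ consist of the products of $g_s(t)f_0(z)$ with polynomials in $(t,z)$. In both cases the coefficients are smooth in $s\in\bar I$. Each $P_j$ preserves $\mathcal A$.

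Every $v\in\mathcal A$ is uniquely a finite sum $\sum_j(\mathfrak a_0^\#)^jg_s\otimes\beta^{(j)}$ with $\beta^{(j)}\in\mathcal A_0$, and $\beta^{(0)}=\Lambda v$. The operator $P_0$ multiplies the $j$-th term by $2jb$. Let $P_0^{-1}$ be its inverse on the terms $j\ge1$, extended by zero on the term $j=0$.

Write $\iota\beta=g_s\otimes\beta$. By (10),
$$\Lambda P_1\iota=2W\partial_s .\tag{11}$$
So the first two WKB equations allow the leading amplitude $g_s\otimes f$ for an *arbitrary* $f(z)$. As in [BR], $f$ is determined at the next order, at the zero of $W$. Put
$$\mathcal E=\Lambda(P_2-P_1P_0^{-1}P_1)\iota .$$

**Lemma 3.** There is $\kappa\in\mathbb C$ such that $(\mathcal Ef)|_{s=s_p}=(H(X)+\kappa)f$ for every $f\in\mathcal A_0$ independent of $s$.

*Proof.* Let $v_0=\iota f$, $v_1=-P_0^{-1}P_1v_0$ and $\mathsf r=\mathfrak a_0v_1+\mathfrak a_1v_0$. By (11), $P_0v_1+P_1v_0=0$, that is,
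$$\mathfrak a_0^\#\mathsf r=-2W\,\partial_sg_s\otimes f .$$
By (10), $\partial_sg_s=\mathfrak a_0^\#\tilde g_s$, where $\tilde g_s$ is a polynomial in $t$ times $g_s$. Since $\mathfrak a_0^\#$ is injective, $\mathsf r=-2W\tilde g_s\otimes f$. Now
$$\mathcal Ef=\Lambda\Big(\mathfrak a_1^\#\mathsf r+2W\partial_sv_1+2(Y\cdot\nabla_yW+W_1)\partial_sv_0-\partial_s^2v_0+(H(Y)+V_1)v_0\Big).$$
Evaluate at $s_p$, where $W=0$. The first term is $\Lambda\bar\zeta_0D_s\mathsf r$, a fixed multiple of $f$. The second term vanishes.

In the remaining terms substitute $Y=X+R$. The term containing $X\cdot\nabla_yW$ vanishes by (10). The cross term in $H(X+R)=H(X)+X\cdot MR+H(R)$ contributes nothing, by parity, because $\xi(s_p)=0$. Apart from $H(X)f$, all that is left are fixed multiples of $f$. ∎

### 3.2 Solution to all orders

Fix $n\ge0$. We seek $v_j\in\mathcal A$ and numbers $\nu_j$, with $\nu_0=\nu_1=0$ and $v_0=g_s\otimes f_n$, such that
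$$\sum_{i=0}^j(P_i-\nu_i)v_{j-i}=0\qquad\text{for all }j.$$
The component of this equation in $\ker\Lambda$ says that
$$v_j=\iota\beta_j-P_0^{-1}\sum_{i\ge1}(P_i-\nu_i)v_{j-i}$$
for some $\beta_j\in\mathcal A_0$, with $\beta_0=f_n$. The $\Lambda$-component at order $1$ holds by (11). At order $j+1$ it reads
$$2W\partial_s\beta_j+(\mathcal E-\nu_2)\beta_{j-1}=\begin{cases}0,&j=1,\\ \nu_{j+1}f_n+\mathcal K_j,&j\ge2,\end{cases}\tag{12}$$
where $\mathcal K_j\in\mathcal A_0$ depends only on $\beta_0,\dots,\beta_{j-2}$ and $\nu_2,\dots,\nu_j$.

The only zero of $W(\cdot,0)$ is the simple zero $s_p$. Hence (12) can be solved for $\beta_j$ exactly when the terms not involving $\beta_j$ balance at $s_p$. The solution is then unique up to adding an $s$-independent element of $\mathcal A_0$.

For $j=1$, Lemma 3 shows that the condition holds with $\nu_2=e_n+\kappa$. For $j\ge2$, let $f$ be the free additive term in $\beta_{j-1}$. The condition is
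$$(H(X)-e_n)f=\nu_{j+1}f_n+(\text{a known finite combination of }f_0,f_1,\dots).$$
It is solvable for exactly one $\nu_{j+1}$. This completes the induction.

Let $\chi_p\in C_c^\infty(\mathcal T_p;[0,1])$ equal $1$ near $p$. For $J\ge2$ put
$$u^J_{p,n}=\varepsilon^{-5/4}\Big(\frac{\omega_0}\pi\Big)^{1/4}\chi_p\Psi\sum_{j=0}^J\varepsilon^jv_j(s,y/\varepsilon),\qquad \mu^J_{p,n}=b_0+\varepsilon\omega_0+\sum_{j=2}^J\varepsilon^j\nu_j .$$
By Taylor's formula, for every $G\in\mathcal D$,
$$\begin{aligned}|Gu^J_{p,n}|&\le C\varepsilon^{-5/4}e^{-\phi/\varepsilon-c|Y|^2},\\ |G(P-\mu^J_{p,n})u^J_{p,n}|&\le C\big(\varepsilon^{J+1}+\mathbf 1_{\operatorname{supp}\nabla\chi_p}\big)\varepsilon^{-5/4}e^{-\phi/\varepsilon-c|Y|^2}.\end{aligned}\tag{13}$$
Since $\phi\sim\frac12\omega(y)(s-\mathsf s(y))^2$ near $s=\mathsf s(y)$, we get $\|u^J_{p,n}\|\to1$ and $\|(P-\mu^J_{p,n})u^J_{p,n}\|=O(\varepsilon^{J+1})$. As $P$ is self-adjoint, all the $\nu_j$ are real.

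## 4. The two lowest eigenvalues

Fix a tube around each well. Call a family $u=u_\varepsilon$ *low* if $\|u\|\to1$ and $\|(P-E)u\|=O(\varepsilon^2)$ for some $0\le E\le b_0+\varepsilon\omega_0+O(\varepsilon^2)$.

**Lemma 4.** Let $u$ be low, and let $\chi$ be a cutoff to a small neighbourhood of a well $p$. Along a subsequence,
$$\varepsilon^{5/4}(\chi u)(s_p+\sqrt\varepsilon\,\varsigma,\varepsilon Y)\longrightarrow(\omega_0/\pi)^{1/4}e^{-\omega_0\varsigma^2/2}\,g_{s_p}\otimes f^p\quad\text{in }L^2(d\varsigma\,dY)$$
for some $f^p\in L^2(\mathbb R)$. Call $(f^-,f^+)$ the *profile* of $u$. Inner products of low families converge to the inner products of their profiles.

*Proof.* By (3), $\int(b-b_0)|u|^2=O(\varepsilon)$, so no mass remains away from the wells. The localization formula
$$\langle(P-E)\chi u,\chi u\rangle=\operatorname{Re}\langle(P-E)u,\chi^2u\rangle+\varepsilon^2\|u\nabla\chi\|^2\tag{14}$$
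shows that its left side is $O(\varepsilon^2)$. Thus $\|\Pi\chi u\|=O(1)$. By (5), (8) and (9),
$$\|T\chi u\|^2+\int(b-b_0)|\chi u|^2=O(\varepsilon),\qquad\|a\chi u\|+\|q\chi u\|+\|y\chi u\|=O(\varepsilon).$$
The rescaled functions are therefore bounded in $H^1$ and have bounded second moments. So they are precompact in $L^2$.

Passing to the limit in $a\chi u$ and $\varepsilon^{-1/2}q\chi u$, we find that every limit is annihilated by $\zeta(p)\cdot\Pi_0$ and by $\partial_\varsigma+\omega_0\varsigma$. This gives the stated form. ∎

The profile of $u^J_{p,n}$ is $f_{p,n}$ at $p$ and $0$ at the other well. These profiles form an orthonormal basis of $L^2(\mathbb R)^2$.

**Proposition 5.** We have $\mu^J_{-,0}=\mu^J_{+,0}=:\mu^J$. The eigenvalues $E_1,E_2$ equal $\mu^J+O(\varepsilon^{J+1})$, and the rest of the spectrum lies above $\mu^J+c\varepsilon^2$. With $u_\pm=u^J_{\pm,0}$, orthonormal eigenfunctions $\psi_1,\psi_2$ satisfy
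$$\psi_i=c_i^-u_-+c_i^+u_++\varrho_i,\qquad\|\varrho_i\|=O(\varepsilon^{J-1}),\tag{15}$$
where the matrix $(c_i^\pm)$ is unitary up to $o(1)$.

*Proof.* For real $E,E'$,
$$|E-E'|\,|\langle u,u'\rangle|\le\|(P-E)u\|\,\|u'\|+\|u\|\,\|(P-E')u'\|.\tag{16}$$
By (H3), $P$ commutes with a unitary or antiunitary map $\mathcal S$ such that $|\mathcal Su|=|u|\circ\sigma$. It is composition with $\sigma$, followed by a gauge transformation and possibly complex conjugation.

The family $\mathcal Su_-$ is low, and its profile lives at $p_+$. Along a subsequence, its inner product with some $u^J_{+,n}$ has a nonzero limit. By (16), $\mu^J_{-,0}=\mu^J_{+,n}$ as polynomials in $\varepsilon$. In the same way $\mu^J_{+,0}=\mu^J_{-,n'}$ for some $n'$. The coefficient of $\varepsilon^2$ increases strictly with $n$, so $n=n'=0$.

The two quasimodes $u_\pm$ give at least two eigenvalues within $O(\varepsilon^{J+1})$ of $\mu^J$. Take $0<c<\min_\pm(e_{\pm,1}-e_{\pm,0})$. By (16), the profile of an eigenfunction with eigenvalue at most $\mu^J+c\varepsilon^2$ is orthogonal to all $f_{\pm,n}$ with $n\ge1$. Such profiles lie in a two-dimensional space, so Lemma 4 excludes three orthonormal eigenfunctions of this kind.

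Finally, $u_\pm$ differ by $O(\varepsilon^{J-1})$ from their projections onto $\operatorname{span}(\psi_1,\psi_2)$. These projections form an asymptotically orthonormal basis, which gives (15). ∎

## 5. Weighted estimates

For a real Lipschitz function $\Phi$ put
$$\langle u,v\rangle_\Phi=\int e^{2\Phi/\varepsilon}u\bar v,\qquad\|u\|_\Phi^2=\langle u,u\rangle_\Phi,\qquad\|u\|_{\Phi,l}=\sum\|\Pi_{i_1}\cdots\Pi_{i_j}u\|_\Phi,$$
where the sum is over all products of length $0\le j\le l$.

Weights may depend on $\varepsilon$, but they satisfy $|\nabla\Phi|\le L$ for a fixed $L$, which need not be small. The constants in $\lesssim$ and the sufficiently large integer $l$ are independent of $\varepsilon$ and $u$. They depend on $\Phi$ only through $L$ and the compact sets involved. We call $\Phi$ *admissible* if $(\partial_\tau\Phi)^2\le b-b_0$ almost everywhere.

We use two standard facts. First, Agmon's identity gives, for $u\in C_c^\infty$,
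$$\operatorname{Re}\langle Pu,u\rangle_\Phi\ge-L^2\|u\|^2_\Phi,\qquad\operatorname{Re}\langle T^2u,u\rangle_\Phi\ge-\|(\partial_\tau\Phi)u\|_\Phi^2.\tag{17}$$
Second, for $G\in\mathcal D$, a compact set $Q$, fixed $j\ge0$, bounded $E$ and smooth $u$,
$$\|\mathbf 1_QGu\|_\Phi\lesssim\|u\|_\Phi+\|(P+2jb-E)u\|_{\Phi,l}.\tag{18}$$
To see this, work on a ball $B(x_0,2\varepsilon)$, gauge away $A(x_0)$, and rescale by $\varepsilon$. The operator becomes uniformly elliptic with uniformly smooth coefficients, and $e^{\Phi/\varepsilon}$ varies by a bounded factor. Summing the interior elliptic estimates over a covering of $Q$ gives (18).

### 5.1 Approximate holomorphy

**Lemma 6.** Let $\Phi$ be admissible and $0\le E\le2b_0$. Let $u$ be smooth and supported in a fixed compact set, and put $F=(P-E)u$. For every $G\in\mathcal D$,
$$\|Gau\|_\Phi\lesssim\mathcal R:=\varepsilon\|u\|_\Phi+\|F\|_{\Phi,l}.$$

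*Proof.* Put $u_j=a^ju$ and $r_j=(P+2jb-E)u_j$. By (6) and (18), $\|Gr_j\|_\Phi\lesssim\mathcal R$ for each $j$ and $G$. Fix $j_0\ge3$ with $2j_0b_0\ge L^2+2b_0+1$. By (17),
$$\|u_{j_0}\|_\Phi\le\|r_{j_0}\|_\Phi.\tag{19}$$
Then (18) gives $\|Gu_{j_0}\|_\Phi\lesssim\mathcal R$ for all $G$.

Suppose this bound holds for $u_{j+1}$, where $j\ge1$. By (5),
$$\big(T^2+(2j+1)b+\varepsilon^2V-E\big)u_j=r_j-a^*u_{j+1}.$$
By admissibility, $(2j+1)b-E-(\partial_\tau\Phi)^2\ge b_0$. The second inequality in (17) therefore gives $\|u_j\|_\Phi\lesssim\mathcal R$, and (18) gives $\|Gu_j\|_\Phi\lesssim\mathcal R$. Descend to $j=1$. ∎

### 5.2 Decay along field lines

**Proposition 7.** Let $\Phi$ be admissible and constant outside a fixed ball, and let $0\le E\le b_0+C_0\varepsilon$. If $u\in\operatorname{Dom}P$ and $F=(P-E)u\in C_c^\infty$, then
$$\int\big(b-b_0-(\partial_\tau\Phi)^2\big)e^{2\Phi/\varepsilon}|u|^2\lesssim\big(\varepsilon\|u\|_\Phi+\|F\|_{\Phi,l}\big)\|u\|_\Phi .$$

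*Proof.* Take smooth functions with $\chi_0^2+\chi_1^2=1$, where $\chi_0$ has compact support and equals $1$ on the ball. Since $[P,\chi_0]\in\varepsilon\mathcal D$, (18) gives $\|G(P-E)\chi_0u\|_\Phi\lesssim\mathcal R$ for all $G$. Lemma 6 and (5) then yield
$$\|(T^2+b-b_0)\chi_0u\|_\Phi\lesssim\mathcal R .$$
By (17), this bounds the contribution of $\chi_0u$.

On $\operatorname{supp}\chi_1$ the weight is constant. The contribution of $\chi_1u$ is bounded by (3) and (14). ∎

**Proof of Theorem 2.** Choose $D'>D$ smaller than the infimum in the statement. Let $\mathsf a(x,s)\ge0$ be the action of the field line from $x$ to $\mathcal F_sx$. For $K\ge1$ define
$$\Phi_K(x)=\min\Big\{D'+1,\ \inf_{s\in\mathbb R}\big[\mathsf a(x,s)+K\operatorname{dist}(\mathcal F_sx,\{p_-,p_+\})\big]\Big\}.$$
By (H1), (H2) and compactness, arcs of unit length have action bounded below. So only a bounded range of $s$ matters, independently of $x$ and $K$. Since $\sqrt{b-b_0}$ is locally Lipschitz, $\Phi_K$ is Lipschitz and constant outside a ball. It vanishes at the wells, and it is admissible by the triangle inequality along field lines.

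For large $K$ we have $\Phi_K>D'$ on $Q$. Otherwise, letting $K\to\infty$ and using compactness, we would find $x\in Q$ and $s$ such that $\mathcal F_sx$ is a well and $\mathsf a(x,s)\le D'$.

Fix such a $K$, and apply Proposition 7 to $\psi$ with $\Phi=\gamma\Phi_K$, where $D/D'<\gamma<1$. We obtain
$$\int(b-b_0)e^{2\Phi/\varepsilon}|\psi|^2\le C\varepsilon\|\psi\|_\Phi^2 .$$
So half of the weighted mass lies in $\{b-b_0\le2C\varepsilon\}$, where $\Phi=O(\sqrt\varepsilon)$. Hence $\|\psi\|_\Phi\le e^{C'/\sqrt\varepsilon}$. Interior estimates on balls of radius $\varepsilon$ now give
$$\sup_Q\,(|\psi|+|\Pi\psi|)\le e^{-D/\varepsilon}\tag{20}$$
for small $\varepsilon$. ∎

### 5.3 Decay across field lines near a well

Proposition 7 gives no information within distance $\sqrt\varepsilon$ of a well. There we need decay at the finer scale $|y|\sim\varepsilon$.

**Proposition 8.** Fix $K>0$, and let $\Phi_0=K\sqrt{\varepsilon^2+|y|^2}$ on a tube. Let $|E-b_0-\varepsilon\omega_0|\le C_0\varepsilon^2$. If $u$ is smooth and supported in a fixed compact subset of the tube, and $F=(P-E)u$, then
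$$\|u\|_{\Phi_0}\lesssim\|u\|_{L^2}+\varepsilon^{-2}\|F\|_{\Phi_0,l}.$$

*Proof.* In this proof, unmarked norms and inner products carry the weight $\Phi_0$. This weight is admissible and commutes with $q$. Put
$$\mathcal M=\varepsilon\|u\|+\varepsilon^{-1}\|F\|_{\Phi_0,l},\qquad\mathcal N=\|qu\|+\|yu\|+\mathcal M .$$
We will show that $\mathcal N\lesssim\mathcal M$.

By Lemma 6, $\|Gau\|\lesssim\mathcal M$ for $G\in\mathcal D$. Let $\mathcal J$ be the left ideal of $\mathcal D$, on the tube, generated by $a,q,y_1,y_2,\varepsilon$. The operators $q$ and $y_i$ commute with $P$ modulo $\varepsilon\mathcal D$. Applying (18) to $qu$, $y_iu$ and $u$ therefore gives
$$\|Gu\|\lesssim\mathcal N\qquad(G\in\mathcal J).\tag{21}$$

*Step 1: a refinement of (6).* Write $[a,q]=\varepsilon G_1$. By (4), $G_1$ has order one in $\Pi$. Since $\nabla m(0)=0$, we have $[a,U]\in\varepsilon\mathcal J$. By (8),
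$$[a,P]=[a,a^*]a+[a,q^*]q+q^*[a,q]+[a,U]\ \in\ 2ba+\varepsilon q^*G_1+\varepsilon\mathcal J .$$
Expanding $[a^j,P]=\sum_ia^i[a,P]a^{j-1-i}$, we get
$$a^jP=(P+2jb)a^j+\varepsilon q^*a^{j-1}G_1+\varepsilon J_j,\qquad J_j\in\mathcal J.\tag{22}$$
As $G_1$ has order one, $[a,[a,G_1]]\equiv0$. Hence $a^{j-1}G_1\in\mathcal J$ for $j\ge3$. With $j_0$ as in Lemma 6, (19), (21) and (22) give
$$\|a^{j_0}u\|\lesssim\varepsilon\mathcal N.\tag{23}$$

*Step 2: descent.* Let $\mathcal C$ be the class of functions $\eta(x,y/\varepsilon)$, where $\eta(x,Y)$ and all its derivatives are bounded, uniformly in $\varepsilon$. This class is stable under products and under $\varepsilon Z$. It contains $Z\Phi_0$, and its elements have bounded $\partial_\tau$-derivative. For $\eta\in\mathcal C$,
$$\langle a^*v,\eta u\rangle=\langle v,\eta au\rangle+\langle v,\tilde\eta u\rangle,\qquad\tilde\eta=-i\varepsilon Z\eta-2i(Z\Phi_0)\eta\in\mathcal C.\tag{24}$$
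We claim that
$$|\langle a^ju,\eta u\rangle|\lesssim\mathcal M\mathcal N\qquad(1\le j\le j_0,\ \eta\in\mathcal C).\tag{25}$$
For $j=j_0$ this follows from (23). Assume it for $j+1$. By (8) and (22),
$$2jb\,a^ju=(a^jF-\varepsilon J_ju)-a^*a^{j+1}u-q^*\big(qa^ju+\varepsilon a^{j-1}G_1u\big)-(U-E)a^ju .$$
Pair this with $\eta_1u$, where $\eta_1=\eta/(2jb)\in\mathcal C$. The four terms are bounded as follows.

- The first is $\lesssim\varepsilon\mathcal N\|u\|\le\mathcal M\mathcal N$.
- The second is $\lesssim\mathcal M^2+\mathcal M\mathcal N$, by (24) and the induction hypothesis.
- The third is $\lesssim\mathcal M\|q\eta_1u\|\lesssim\mathcal M\mathcal N$.
- The fourth is $\lesssim\mathcal M\|(U-E)u\|\lesssim\mathcal M\mathcal N$.

Since $\mathcal M\le\mathcal N$, this proves (25).

*Step 3: conclusion.* By (24) and (25), $|\langle a^*au,u\rangle|\lesssim\mathcal M\mathcal N$. Also $|\langle F,u\rangle|\le\mathcal M^2$. Now (8) and (9) give
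$$\|qu\|^2+\|yu\|^2\lesssim\mathcal M\mathcal N ,$$
so $\mathcal N\lesssim\mathcal M$. In particular, for every $R_0>0$,
$$R_0\|\mathbf 1_{|y|\ge R_0\varepsilon}\,u\|\le C\|u\|+C\varepsilon^{-2}\|F\|_{\Phi_0,l}.$$
Take $R_0=2C$. Since $e^{\Phi_0/\varepsilon}$ is bounded on $\{|y|\le R_0\varepsilon\}$, the proposition follows. ∎

## 6. Weighted approximation of the eigenfunctions

Assume $S<\infty$. Put $\varphi_p(s)=|\int_{s_p}^sw|$, so that $\varphi_p(s)=\phi_p(s,0)$. We take the tubes
$$\mathcal T_p=\{\varphi_p<S/2+3\delta,\ |y|<r\}.$$
For small $\delta$, and then small $r$, they are embedded and $|\phi_p-\varphi_p|\le\delta$. They meet only near the action midpoints of the minimizing arcs. Near the midpoint of $\Gamma$ they share the same coordinates and gauge. Choose $\chi_p=1$ on a neighbourhood of $\{\varphi_p\le S/2+2\delta,\ |y|\le r/2\}$.

On $\mathcal T_p$ let
$$\rho_p=\phi_p+|y|^2,\qquad\Phi_p=\rho_p+K|y|,$$
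and let $\rho_p=\Phi_p=+\infty$ elsewhere. On the tube, both $\rho_p$ and $b-b_0$ are comparable to $|x-p|^2$. We have $\phi_p=\varphi_p+O(|y|)$, and $\varphi_-+\varphi_+=S+O(|y|)$ on the overlaps. So we can fix $K\ge4S/r$ large enough that
$$\Phi_p\ge\varphi_p+\tfrac K2|y|\ \text{ on }\mathcal T_p,\qquad\Phi_+\ge S-\varphi_-\ \text{ on }\mathcal T_-.\tag{26}$$
Define
$$\Phi=\min(S/2,\Phi_-,\Phi_+).$$
By (26), $\Phi$ is Lipschitz and equals $S/2$ outside a compact subset of the tubes. It is admissible because $W_p^2=b-m_p\le b-b_0$.

**Proposition 9.** Let $|E-b_0-\varepsilon\omega_0|\le C_0\varepsilon^2$. There are $N_0$ and $l$ such that, for $u\in\operatorname{Dom}P$ with $F=(P-E)u\in C_c^\infty$,
$$\|u\|_\Phi\le\varepsilon^{-N_0}\big(\|u\|+\|F\|_{\Phi,l}\big).$$

*Proof.* For $N\ge1$, define $\tilde\Phi$ like $\Phi$, with $\rho_p$ replaced on $\mathcal T_p$ by
$$\tilde\rho_p=\rho_p-N\varepsilon\log\max\big(1,\rho_p/N\varepsilon\big).$$
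Then $\Phi-C_N\varepsilon|\log\varepsilon|\le\tilde\Phi\le\Phi$. For small $\varepsilon$, the weight $\tilde\Phi$ is admissible and constant outside the tubes. Its Lipschitz constant is bounded independently of $N$.

Let $\mathcal O=\bigcup_p\{\rho_p\le N\varepsilon\}$. On $\mathcal T_p\setminus\mathcal O$,
$$b-b_0-(\partial_\tau\tilde\rho_p)^2\ge(b-b_0)\big(1-(1-N\varepsilon/\rho_p)^2\big)\ge cN\varepsilon .$$
Where $\tilde\Phi=S/2$, we have $b-b_0\ge c$. Proposition 7 therefore gives
$$cN\varepsilon\big(\|u\|^2_{\tilde\Phi}-\|\mathbf 1_{\mathcal O}u\|^2_{\tilde\Phi}\big)\le C\big(\varepsilon\|u\|_{\tilde\Phi}+\|F\|_{\Phi,l}\big)\|u\|_{\tilde\Phi},$$
with $c$ and $C$ independent of $N$. Fixing $N$ large, we obtain
$$\|u\|_{\tilde\Phi}\lesssim\|\mathbf 1_{\mathcal O}u\|_{\tilde\Phi}+\varepsilon^{-1}\|F\|_{\Phi,l}.\tag{27}$$

Let $\chi$ be a cutoff to a small fixed neighbourhood of $p$, on which $\Phi=\Phi_p$ and $\tilde\Phi=\tilde\rho_p+K|y|$. The weight $\Phi_0$ of Proposition 8, with the same $K$, satisfies:

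- $\tilde\Phi\le\Phi_0+N\varepsilon$ on $\{\rho_p\le N\varepsilon\}$;
- $\Phi_0\le\Phi+K\varepsilon$ on $\operatorname{supp}\chi$;
- $\Phi_0\le\tilde\Phi-c$ on $\operatorname{supp}\nabla\chi$.

Apply Proposition 8 to $\chi u$, and estimate $[P,\chi]u$ by (18). Summing over the two wells gives
$$\|\mathbf 1_{\mathcal O}u\|_{\tilde\Phi}\lesssim\|u\|+\varepsilon^{-2}\|F\|_{\Phi,l}+\varepsilon^{-2}e^{-c/\varepsilon}\|u\|_{\tilde\Phi}.$$
Insert this in (27) and absorb the last term. Replacing $\tilde\Phi$ by $\Phi$ costs a fixed power of $\varepsilon$. ∎

On $\mathcal T_p$ we have $(\Phi-\phi_p)/\varepsilon\le(K+r)|Y|$. On $\operatorname{supp}\nabla\chi_p$, either $|y|\ge r/2$ or $\phi_p\ge\Phi+\delta$. So (13) gives
$$\|u_\pm\|_{\Phi,l}=O(\varepsilon^{-1/4}),\qquad\|(P-E_i)u_\pm\|_{\Phi,l}=O(\varepsilon^J).\tag{28}$$
The remainders in (15) satisfy $(P-E_i)\varrho_i=-\sum_\pm c_i^\pm(P-E_i)u_\pm\in C_c^\infty$. Proposition 9 and (18) now yield, for every compact $Q$,
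$$\|\varrho_i\|_\Phi+\|\mathbf 1_Q\Pi\varrho_i\|_\Phi=O(\varepsilon^{J-1-N_0}).\tag{29}$$
Here $N_0$ does not depend on $J$. We fix $J\ge N_0+3$.

## 7. Proof of Theorem 1

Let $\theta\in C_c^\infty(\mathbb R^3;[0,1])$ equal $1$ on a fixed neighbourhood of $p_-$ and $0$ on a fixed neighbourhood of $p_+$. Consider the anti-Hermitian form
$$\mathcal W(u,v)=\langle[P,\theta]u,v\rangle,$$
and let $\|\mathcal W\|$ be the norm of its restriction to $\operatorname{span}(\psi_1,\psi_2)$. We have
$$\mathcal W(\psi_i,\psi_j)=(E_j-E_i)\langle\theta\psi_i,\psi_j\rangle .$$
If $E_1\ne E_2$, both eigenvalues are simple, so $|\psi_i|\circ\sigma=|\psi_i|$. Then (15) gives $|c_i^\pm|^2=\frac12+o(1)$ and $|\langle\theta\psi_1,\psi_2\rangle|=\frac12+o(1)$. If $E_1=E_2$, then $\|\mathcal W\|=0$. In either case,
$$E_2-E_1=(2+o(1))\,\|\mathcal W\|.\tag{30}$$

### Case (c)

The compact sets $\{d_{\mathbf B}(\cdot,p_\pm)\le D+1\}$ are disjoint. Take a fixed $\theta$ equal to $1$ near the one containing $p_-$ and to $0$ near the other. Estimate (20) with $Q=\operatorname{supp}\nabla\theta$ gives $\|\mathcal W\|=O(e^{-2D/\varepsilon})$. By (30), this proves (c).

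### Reduction to the WKB solutions when $S<\infty$

Let $\Theta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Take
$$\theta=\chi_-\,\Theta\big((\varphi_--S/2)/\varepsilon\big).$$
Then $\varepsilon\nabla\theta=O(1)$, and (26) gives $\Phi\ge S/2-\varepsilon$ on $\operatorname{supp}\nabla\theta$. By (5) and (7),
$$\mathcal W(u,v)=\langle[a,\theta]u,av\rangle-\langle au,[a,\theta]v\rangle+\varepsilon^2\int\partial_s\theta\,\big(u\,\partial_s\bar v-\bar v\,\partial_su\big)\,ds\,dy.\tag{31}$$
Put $\Delta=\varepsilon^{1/2}e^{-S/\varepsilon}$. By (28) and (29), every term of $\mathcal W(\psi_i,\psi_j)$ that contains a remainder $\varrho$ is $o(\Delta)$.

Next consider the terms $\mathcal W(u_p,u_{p'})$. By (13), the region where $|y|$ exceeds any fixed positive number is negligible. What remains is a layer of width $O(\varepsilon)$ in $s$ at each of the two points where $\varphi_-=S/2$. In these layers $\phi_p=S/2+O(\varepsilon+|y|)$ wherever $u_p\neq0$.

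Since $\mathfrak a_0v_0=0$ and $q\Psi=0$, in the layers we have
$$|u_p|+\varepsilon^{-1}|au_p|+\varepsilon^{-1}|(\varepsilon\partial_s+W_p)u_p|\le C\varepsilon^{-5/4}e^{-S/2\varepsilon-c|Y|^2}.$$
Therefore
$$\mathcal W(u_p,u_{p'})=\varepsilon\int\partial_s\theta\,(W_p-W_{p'})\,u_p\overline{u_{p'}}\,ds\,dy+O(\varepsilon\Delta).\tag{32}$$
In particular the diagonal terms are $o(\Delta)$. As $(c_i^\pm)$ is asymptotically unitary,
$$\|\mathcal W\|=|\mathcal W(u_-,u_+)|+o(\Delta).\tag{33}$$

### Case (a)

Only the layer at $s_*$ meets the support of $u_+$. At $(s_*,0)$ we have $W_-=-W_+=w(s_*)$. Since $\nabla m_\pm(0)=0$, differentiating the definition of $\phi_\pm$ gives
$$\phi_-+\phi_+=S+k\cdot y+O(|y|^2)\tag{34}$$
for $s$ near $s_*$. Substitute $y=\varepsilon Y$ in (32). The integral of $\partial_s\theta$ across the layer is $-1$, so dominated convergence gives
$$\frac{\mathcal W(u_-,u_+)}\Delta\longrightarrow c_\Gamma:=-2\sqrt{\frac{\omega_0}\pi}\,w(s_*)\,(\alpha_-\alpha_+)(s_*,0)\,\big\langle e^{-k\cdot Y}g^-_{s_*}\otimes f_{-,0},\ g^+_{s_*}\otimes f_{+,0}\big\rangle .$$
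Since $Y=X+R$, the inner product equals
$$\langle e^{-k\cdot R}g^-_{s_*},g^+_{s_*}\rangle\;\langle e^{-k\cdot X}f_{-,0},f_{+,0}\rangle .$$

We claim that the first factor has modulus one. Up to phases, $g^\pm_{s_*}=e^{\xi_\pm\cdot R}g^0$ with the same normalized Gaussian $g^0$. Applying $Z$ to (34) gives $\xi_-+\xi_+=k$. By the Baker–Campbell–Hausdorff formula, $e^{\xi_+\cdot R}e^{-k\cdot R}e^{\xi_-\cdot R}$ is then a scalar of modulus one. This proves the claim.

Finally, $(\alpha_-\alpha_+)(s_*,0)$ is the exponential in (2). Hence $|c_\Gamma|=C_\Gamma/2$. By (30) and (33),
$$\lambda_2-\lambda_1=\varepsilon^2(E_2-E_1)=(C_\Gamma+o(1))\,\varepsilon^{5/2}e^{-S/\varepsilon},$$
which is (a).

### Case (b)

Write $\mathcal W=\mathcal W_\Gamma+\mathcal W_{\Gamma'}$ by splitting the integrals in (31) into the parts $s>s_-$ and $s<s_-$ of $\mathcal T_-$. The derivations of (32) and (33) apply to each part separately. As in case (a), $\mathcal W_\Gamma(u_-,u_+)=(c_\Gamma+o(1))\Delta$.

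Near the midpoint of $\Gamma'$, the coordinates of the two tubes are related by a map $(s,y)\mapsto(s+\mathsf t(y),\mathsf y(y))$ with $\mathsf y(0)=0$. The difference of their gauge functions $\vartheta_0$ has differential $y_1dy_2-\mathsf y_1d\mathsf y_2$, and it equals $\Xi$ on the field line. So this difference is $\Xi+O(|y|^2)$, a smooth function of $y$ alone. Dominated convergence in (32) now gives
$$\mathcal W_{\Gamma'}(u_-,u_+)=\big(c'e^{-i\Xi/\varepsilon^2}+o(1)\big)\Delta$$
for a constant $c'\in\mathbb C$. In particular $\|\mathcal W_{\Gamma'}\|=(|c'|+o(1))\Delta$.

The norm $\|\mathcal W_{\Gamma'}\|$ depends only on $\theta$ and on the true eigenspace. We may therefore recompute it, keeping $\mathcal T_-$ and $\theta$ but parametrizing the tube at $p_+$ by continuation along $\Gamma'$. (Take $\delta$ and $r$ small enough for both choices.) The two charts then agree at the midpoint of $\Gamma'$, and the computation of case (a) gives $|c'|=C_{\Gamma'}/2$.

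By (30) and (33),
$$E_2-E_1=\big(2\,|c_\Gamma+c'e^{-i\Xi/h}|+o(1)\big)\Delta .$$
This is (b), with $\varkappa=\arg(c_\Gamma/c')$. ∎

## References

[BHR] V. Bonnaillie-Noël, F. Hérau, N. Raymond, *Purely magnetic tunneling effect in two dimensions*, Invent. Math. 227 (2022).

[BR] Y. Bonthonneau, N. Raymond, *WKB constructions in bidimensional magnetic wells*, arXiv:1711.04475.

[FGMR] S. Fournais, Y. Guedes Bonthonneau, L. Morin, N. Raymond, *Tunneling between magnetic wells in two dimensions*, arXiv:2502.17290.

[FMR] S. Fournais, L. Morin, N. Raymond, *Purely magnetic tunneling between radial magnetic wells*, Rev. Mat. Iberoam. 41 (2025), 1367–1392.

[FSW] C. L. Fefferman, J. Shapiro, M. I. Weinstein, *Quantum tunneling and its absence in deep wells and strong magnetic fields*, arXiv:2412.21100.

[H] C. Herring, *Critique of the Heitler–London method of calculating spin couplings at large distances*, Rev. Mod. Phys. 34 (1962).

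[HK] B. Helffer, Y. Kordyukov, *Eigenvalue estimates for a three-dimensional magnetic Schrödinger operator*, arXiv:1203.4021.

[HKRV] B. Helffer, Y. Kordyukov, N. Raymond, S. Vũ Ngọc, *Magnetic wells in dimension three*, Anal. PDE 9 (2016); arXiv:1505.03434.

[HM] B. Helffer, A. Mohamed, *Semiclassical analysis for the ground state energy of a Schrödinger operator with magnetic wells*, J. Funct. Anal. 138 (1996).

[HS] B. Helffer, J. Sjöstrand, *Multiple wells in the semi-classical limit I*, Comm. Partial Differential Equations 9 (1984).

[S] B. Simon, *Semiclassical analysis of low lying eigenvalues, II. Tunneling*, Ann. of Math. 120 (1984).

[T] F. Treves, *Concatenations of second-order evolution equations applied to local solvability and hypoellipticity*, Comm. Pure Appl. Math. 26 (1973).
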